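# The pressure in Brenier's least action principle is Sobolev but not semiconcave

Claude

*Autonomous unpublished manuscript*

**Abstract.** The pressure of a minimizing generalized incompressible flow is known to lie in $L^2_{\rm loc}(BV)$. Brenier conjectured that it is semiconcave, or at least that its spatial Hessian is a measure. We disprove both statements in every dimension. We also improve the known regularity: on the torus, $\nabla p$ is a function in $L^{(d+2)/(d+1)}_{\rm loc}$, and almost every particle obeys Newton's law. For $d\ge5$, one derivative is the largest order of differentiability that holds uniformly in the data.

## 1. The problem and the results

Let $D$ be $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ or $[0,1]^d$. A *datum* is a measure $\gamma$ on $D\times D$ whose two marginals are Lebesgue measure. Brenier's relaxation [B89] of Arnold's least action principle for the Euler equations is to minimize
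$$\mathcal A(\eta)=E_\eta\int_0^1\tfrac12|\dot\omega|^2\,dt$$
over measures $\eta$ on paths $\omega:[0,1]\to D$. The constraints are that $(\omega(0),\omega(1))$ has law $\gamma$ and that every $\omega(t)$ has Lebesgue law. Here $E_\eta$ is integration against $\eta$. The pressure $p$ is the Lagrange multiplier of the second constraint, and $\nabla p$ depends only on $\gamma$ [B93].

### Previous results

Brenier [B99] proved that $\nabla p$ is a locally finite measure. Ambrosio and Figalli [AF08] improved this to
$$p\in L^2_{\rm loc}((0,1);BV_{\rm loc}),$$
which is, to my knowledge, the best known result. They deduced that almost every path locally minimizes the Lagrangian with potential $p$ [AF09]. Figalli and Mandorino [FM] obtained Newton's equation for these paths under the assumption that $p$ is Sobolev.

Brenier [B13, §4] gave a pressure that is semiconcave but not $C^1$. He proposed that the regularity to be expected is "semi-concavity, or, at least, measure-valued second order space derivatives". The conjecture is recorded as open in [Ba], [LS], [CL] and, in July 2026, [CP].

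### New results

**Theorem 1 (both forms of the conjecture are false).** Let $d\ge1$, and let $D=\mathbb T^d$ or $[0,1]^d$. Below, $U\subset D$ is any open set meeting $\{x_1=1/2\}$.

(a) There is an almost everywhere invertible measure-preserving map $h$ of $[0,1]$ such that the pressure between the identity and $x\mapsto(h(x_1),x_2,\dots,x_d)$ satisfies
$$p\notin L^1(T;W^{s,1}(U))$$
for every $s>3/2$ and every nonempty open interval $T\subset(0,1)$. In particular, $D_x^2p$ is not a locally finite measure on $T\times U$.

(b) There is a datum such that, for almost every $t$, $D_x^2p(t,\cdot)$ is not a locally finite measure on $U$. In particular, $p(t,\cdot)$ is not semiconcave there.

The last assertion of (a) follows from the first. A measure-valued Hessian gives second differences of size $O(|y|^2)$ in $L^1_{\rm loc}$, and hence local $L^1_tW^{s,1}_x$ regularity for all $s<2$.

In the next two theorems $D=\mathbb T^d$ and $p(t,\cdot)$ has mean zero.

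**Theorem 2 (Sobolev regularity).** Let $T=[\tau,1-\tau]$ with $0<\tau\le1/4$. For every datum and every minimizer $\eta$,
$$\int_T\!\int_{\mathbb T^d}\Big(|\nabla p|^{\frac{d+2}{d+1}}+|p|^{\frac{d+2}{d}}\Big)+E_\eta\int_T|\dot\omega|^{2+\frac4d}\le C(d,\tau).$$
Also $\|p\|_{L^2(T;W^{1,1})}\le C(d,\tau)$. Moreover, $\eta$-almost every path belongs to $W^{2,(d+2)/(d+1)}_{\rm loc}(0,1)$ and satisfies
$$\ddot\omega=-\nabla p(t,\omega).$$

**Theorem 3 (limits of a priori estimates).** Put $s_d=3/2$ for $d\le3$, $s_4=5/4$, and $s_d=1$ for $d\ge5$. For every $s>s_d$ and every nonempty open interval $T\subset(0,1)$,
$$\sup_\gamma\|p_\gamma\|_{L^1(T;W^{s,1}(\mathbb T^d))}=\infty .$$

Thus the order of differentiability in the estimate of Theorem 2 is optimal for $d\ge5$. We do not determine the optimal order for $d\le4$, or the optimal integrability of $\nabla p$.

### Method

The starting point is Daudin's treatment [D] of a single smooth state constraint for the Fokker–Planck equation. He penalizes the constraint and uses the optimality system to differentiate it twice in time. The penalty enters with a favourable sign. As a result, a multiplier expected to be a measure is a function, and optimal controls are regular in time.

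Section 3 adapts this scheme to incompressibility, which consists of infinitely many constraints. Daudin's argument at a maximum point is replaced by a pairing with the multiplier. The space and time variations that we use go back to [B99].

For the counterexamples, the twice-differentiated constraint is the classical pressure equation (2) below. We use it to compute the pressure generated by many dilute beams of particles.

## 2. Facts used

Write $\mathcal M$ for the spatial Hardy–Littlewood maximal operator.

**(F1)** [B89, AF09] Minimizers exist, and their action is at most $C(d)$. The kinetic energy $E_\eta|\dot\omega(t)|^2$ of a minimizer is almost everywhere constant in time. The restriction of a minimizer to a time subinterval is minimizing for its own endpoint law.

We also use the problem on an interval $I\subset\mathbb R$, with unnormalized Lebesgue measure. By scaling, its minimal action is at most $C|I|^3$.

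**(F2)** [B93, AF09] For every minimizer and every test field $\alpha$ supported in the interior of $(0,1)\times D$,
$$\langle p,\operatorname{div}\alpha\rangle=-E_\eta\int_0^1\dot\omega\cdot\frac d{dt}\alpha(t,\omega)\,dt. \tag{1}$$

**(F3)** ([AF09]; [AF10, Theorem 4.3]) On $\mathbb T^d$, the pressure has a representative, with $|p|\le C\mathcal Mp$ pointwise, for which the following holds. Almost every path of any minimizer minimizes
$$\int_a^b\Big(\tfrac12|\dot\sigma|^2-p(t,\sigma)\Big)dt$$
on every $[a,b]\subset(0,1)$, among $H^1$ paths with the same endpoints and with $\mathcal Mp(t,\sigma(t))\in L^1(a,b)$. The smooth maximal function used in [AF09] is bounded by $C\mathcal Mp$.

**(F4)** [Ba, Theorem 2] On $\mathbb T^d$, weak convergence of data implies distributional convergence of pressure gradients.

Define the *energy density* of an incompressible flow by
$$e(t,x)=E_\eta\big[\,|\dot\omega(t)|^2\,\big|\,\omega(t)=x\big].$$
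If $f$ is smooth and compactly supported in time, incompressibility gives $E_\eta\int\nabla f\cdot\dot\omega=-\iint\partial_tf=0$. Taking $\alpha=\nabla\chi$ in (1) and $f=\partial_t\chi$, we obtain
$$\langle p,\Delta\chi\rangle=-E_\eta\int_0^1D^2\chi(t,\omega)\,\dot\omega\cdot\dot\omega\,dt. \tag{2}$$

## 3. Penalization and a second-order estimate

In Sections 3 and 4, $D=\mathbb T^d$, $T=[\tau,1-\tau]$, and constants do not depend on the datum.

**Proposition 4.** The distribution $\nabla p$ is a function on $T\times\mathbb T^d$. For the energy density $e$ of some minimizer,
$$\int_T\!\int_{\mathbb T^d}\frac{|\nabla p|^2}{1+e}\le C(d,\tau). \tag{3}$$

*Proof.* **Step 1: the penalized problem.** Let $\mathcal A_*$ be the minimal action. Let $\Pi_n$ be the Fourier projection onto the modes $m\in\mathbb Z^d$ with $0<|m|\le n$. Among all path laws with endpoint law $\gamma$, minimize
$$\mathcal A(\eta)+\frac n2\int_0^1\|\Pi_n\rho_t\|_{L^2}^2\,dt,\qquad \rho_t=\text{law of }\omega(t).$$
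The action is lower semicontinuous with tight sublevel sets, and the penalty is weakly continuous. So a minimizer $\eta_n$ exists, and the minimum is at most $\mathcal A_*$.

Let $\rho^n_t$ be its marginals and put $p_n(t)=-n\Pi_n\rho_t^n$. For $f$ in the range of $\Pi_n$,
$$\int f\,d\rho^n_t=-\frac1n\int f\,p_n(t)\,dx. \tag{4}$$

Differentiating along convex combinations shows that $\eta_n$ minimizes $E\int(\frac12|\dot\omega|^2-p_n(t,\omega))$ under the endpoint constraint alone. By measurable selection of minimizing paths, $\eta_n$-almost every path minimizes this integral between its endpoints.

The potential $p_n$ is a trigonometric polynomial with coefficients continuous in time. The minimizing paths therefore satisfy $\ddot\omega=-\nabla p_n(t,\omega)$. For fixed $n$, their actions and accelerations, and hence their velocities, are uniformly bounded. The Fourier coefficients of $\rho^n_t$ are then $C^2$ in time. Thus $p_n$ is $C^2$ in time and the paths are $C^3$.

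**Step 2: the second variation is a square.** Along such a path, put $V=D^2p_n(t,\omega)$. Then
$$Q(y)=\int_0^1\big(|\dot y|^2-Vy\cdot y\big)\,dt\ge0\qquad(y\in H^1_0).$$
Solve $\ddot X+VX=0$ with $X(0)=0$ and $\dot X(0)=\mathrm{Id}$. By Jacobi's necessary condition, $X$ is invertible on $(0,1)$. The matrix $S=\dot XX^{-1}$ is symmetric and satisfies $\dot S+S^2+V=0$. For $y$ compactly supported in $(0,1)$, integration by parts gives
$$Q(y)=\int_0^1|\dot y-Sy|^2\,dt. \tag{5}$$

**Step 3: the penalty has a favourable sign.** Fix $\zeta\in C_c^\infty(0,1)$ equal to $1$ on $T$, and write $E=E_{\eta_n}$. Let $\mathbf e_i$ be the coordinate vectors. By (4) with $f=\Delta p_n(t)$,
$$E\sum_iQ(\zeta\mathbf e_i)=d\int\dot\zeta^2-\frac1n\int\zeta^2\|\nabla p_n\|_2^2\le d\int\dot\zeta^2. \tag{6}$$

Next, differentiating Newton's equation gives $\omega'''=-\partial_t\nabla p_n-V\dot\omega$. Substituting for $V\dot\omega$ and integrating by parts, we find
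$$Q(\zeta\dot\omega)=\int\big(\dot\zeta^2|\dot\omega|^2+\zeta^2\,\nabla\partial_tp_n\cdot\dot\omega\big)\,dt.$$
Differentiate (4) in time with $f$ fixed, and then take $f=\partial_tp_n(t)$. This yields
$$E\,Q(\zeta\dot\omega)=E\int\dot\zeta^2|\dot\omega|^2-\frac1n\int\zeta^2\|\partial_tp_n\|_2^2\le2\|\dot\zeta\|_\infty^2\mathcal A_*. \tag{7}$$

Apply (5) in (6) and (7), and keep only the integrals over $T$. With the Frobenius norm on matrices,
$$E\int_T\big(|S|^2+|\ddot\omega-S\dot\omega|^2\big)\le C.$$
Since $|\ddot\omega|^2\le(|\ddot\omega-S\dot\omega|^2+|S|^2)(1+|\dot\omega|^2)$, we conclude that
$$E_{\eta_n}\int_T\frac{|\ddot\omega|^2}{1+|\dot\omega|^2}\le C$$
uniformly in $n$. For a test field $\alpha$ with time support in $T$, integration by parts and Cauchy–Schwarz now give
$$\Big|E_{\eta_n}\int\dot\omega\cdot\frac d{dt}\alpha(t,\omega)\Big|\le C\Big(E_{\eta_n}\int(1+|\dot\omega|^2)|\alpha(t,\omega)|^2\Big)^{1/2}. \tag{8}$$

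**Step 4: the limit.** A subsequence of $\eta_n$ converges weakly to some $\eta$. Since $\int\|\Pi_n\rho^n_t\|_2^2\,dt\le2\mathcal A_*/n$, the limit is incompressible. Since $\mathcal A(\eta_n)\le\mathcal A_*$, it is a minimizer and $\mathcal A(\eta_n)\to\mathcal A(\eta)$.

By Skorokhod's theorem, realize these laws by random paths with $\omega_n\to\omega$ uniformly, almost surely. The velocities converge weakly in $L^2(dP\,dt)$ and their norms converge, so they converge strongly. Both sides of (8) therefore pass to the limit. By (1),
$$|\langle\nabla p,\alpha\rangle|\le C\Big(\iint(1+e)|\alpha|^2\Big)^{1/2}.$$
The Riesz representation theorem in $L^2((1+e)\,dx\,dt)$ gives $\nabla p=(1+e)G$ with $\iint(1+e)|G|^2\le C$. This is (3). ∎

## 4. Proof of Theorem 2

We first bound velocities in terms of the pressure. Comparison with chords as a source of higher integrability appears in [C].

**Lemma 5.** For every minimizer and every $q\in(1,\infty)$,
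$$\|e\|_{L^q(T\times\mathbb T^d)}\le\Big(E_\eta\int_T|\dot\omega|^{2q}\Big)^{1/q}\le C\big(1+\|p\|_{L^q(T\times\mathbb T^d)}\big).$$
The constant is uniform for $q$ in compact subsets of $(1,\infty)$.

*Proof.* The first inequality is Jensen's. For the second, assume $p\in L^q$. By the maximal theorem and incompressibility, $F(t)=\mathcal Mp(t,\omega(t))$ and $\mathcal M\mathcal Mp(t,\omega(t))$ belong to $L^q(T)$ for almost every path. Fix such a path satisfying (F3).

Let $T'\subset T$ be an interval. Let $c$ be any constant-velocity path in $\mathbb T^d$ that agrees with $\omega$ at the ends of $T'$. Put $r=\operatorname{dist}(\omega,c)$, so that $|\dot r|\le|\dot\omega-\dot c|$. Consider the competitors
$$\sigma_z=c+\tfrac12rz,\qquad z\text{ uniform in the unit ball}.$$

We have $B(c,r/2)\subset B(\omega,3r/2)$, in suitable lifts. So the averages over $z$ of $|p(t,\sigma_z)|$ and $\mathcal Mp(t,\sigma_z)$ are at most $CF$ and $C(F+\mathcal M\mathcal Mp(t,\omega))$, respectively. This also holds when $r=0$. Hence almost every $\sigma_z$ is allowed in (F3), and averaging gives
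$$\int_{T'}|\dot\omega|^2\le\int_{T'}\Big(|\dot c|^2+\tfrac14|\dot\omega-\dot c|^2+CF\Big). \tag{9}$$

Taking $T'=T$ and $c$ a shortest geodesic gives $\int_T|\dot\omega|^2\le C(1+\int_TF)$. Taking $\dot c$ equal to the mean $(\dot\omega)_{T'}$ gives
$$\int_{T'}|\dot\omega-(\dot\omega)_{T'}|^2\le C\int_{T'}F .$$
Thus the sharp maximal function of $\dot\omega$ on $T$ is at most $C(\mathcal M_tF)^{1/2}$, where $\mathcal M_t$ is the maximal operator in time on $T$.

The Fefferman–Stein inequality [FS], in its local form $\|f-f_T\|_{L^{2q}(T)}\le C\|f^\#\|_{L^{2q}(T)}$ for $f\in L^1(T)$, now gives
$$\int_T|\dot\omega|^{2q}\le C\Big(1+\int_TF^q\Big).$$
Integrate against $\eta$ and use incompressibility and the spatial maximal theorem. ∎

**Integrability.** Take the minimizer of Proposition 4. Put $W=1+e$ and $g=|\nabla p|/\sqrt W$. Then $\|g\|_{L^2(T\times\mathbb T^d)}\le C$, and $\|W(t)\|_1\le C$ by (F1). Hence $\|\nabla p(t)\|_1\le C\|g(t)\|_2$, which proves the $L^2W^{1,1}$ bound.

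Suppose $d\ge2$. Set
$$\vartheta=1-\frac2d,\qquad q_0=1,\qquad \frac1{q_{n+1}}=\frac12+\frac{\vartheta}{2q_n}.$$
The sequence $q_n$ is nondecreasing, $q_1=d/(d-1)$, and $q_n\to(d+2)/d$. For given $n$, define $a,b\ge1$ by
$$\frac1b=1-\vartheta+\frac\vartheta{q_n},\qquad \frac1a=\frac12+\frac1{2b}=\frac1{q_{n+1}}+\frac1d.$$
The Sobolev, Hölder and interpolation inequalities give
$$\|p(t)\|_{q_{n+1}}\le C\|\nabla p(t)\|_a\le C\|g(t)\|_2\|W(t)\|_b^{1/2}\le C\|g(t)\|_2\|W(t)\|_{q_n}^{\vartheta/2}.$$
Apply Hölder's inequality in time, and then Lemma 5. In space-time norms,
$$\|p\|_{q_{n+1}}\le C\|W\|_{q_n}^{\vartheta/2},\qquad \|W\|_{q_{n+1}}\le C\big(1+\|W\|_{q_n}^{\vartheta/2}\big).$$
The constants are independent of $n$, because $d/(d-1)\le q_{n+1}\le2$. Since $\vartheta/2<1$, these norms stay bounded. So $W$ and $p$ are bounded in $L^{(d+2)/d}$.

If $d=1$, (2) gives $p=-e+\int e\,dx$. Hence $\|W(t)\|_\infty\le C(1+\|g(t)\|_2)$ and $\iint W^3\le C$. This is the same conclusion.

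In all dimensions, $|\nabla p|=g\sqrt W$ is therefore bounded in $L^{(d+2)/(d+1)}$. Lemma 5 gives the velocity bound for every minimizer.

**Newton's law.** We include the short argument; compare [FM]. Let $\eta$ be any minimizer and $y\in C_c^\infty((0,1);\mathbb R^d)$. For each $\epsilon$, the point $\omega(t)+\epsilon y(t)$ has Lebesgue law. So this competitor is almost surely allowed in (F3), and
$$\int\Big(\epsilon\,\dot\omega\cdot\dot y+\frac{\epsilon^2}2|\dot y|^2\Big)\ge\int\big(p(t,\omega+\epsilon y)-p(t,\omega)\big).$$
Since $p\in L^1_{\rm loc}W^{1,1}$, the right side divided by $\epsilon$ converges in $L^1(\eta)$ to $\int\nabla p(t,\omega)\cdot y$. Letting $\epsilon\to0$ from both sides gives $\int\dot\omega\cdot\dot y=\int\nabla p(t,\omega)\cdot y$ almost surely.

A countable dense family of $y$ yields $\ddot\omega=-\nabla p(t,\omega)$. The integrability of $\ddot\omega$ follows from incompressibility. ∎

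## 5. Dilute beams

We superpose $N$ beams of density about $\theta$, each modulated at frequency $k$. When $\theta\ll k^{-2}$, every minimizer retains the modulations. Together they produce a pressure oscillation of size about $\theta\sqrt N$.

### 5.1 Frequencies and velocities

Write $\Lambda=\log k$ and $\hat\xi=\xi/|\xi|$. We need $N\le k^2$ pairs $(\xi_j,v_j)\in2\pi\mathbb Z^d\times\mathbb R^d$, with $\xi_i\ne\pm\xi_j$ for $i\ne j$, such that for every $j$
$$k\le|\xi_j|\le Ck,\quad |v_j|\le\tfrac14,\quad|\hat\xi_j\cdot v_j|\ge c,\quad\sum_{i\ne j}\frac1{|\xi_i\cdot(v_j-v_i)|^2}\le C\Lambda. \tag{10}$$
Throughout this section $k\to\infty$, and constants are independent of $k$.

**Family A** (any $d$). Fix $0<\lambda\le1/4$. Put $L=\lceil\log N\rceil$, $k=LN$, and
$$\xi_j=2\pi L(N+j)\,\mathbf e_1,\qquad v_j=\lambda\frac{N+j}{2N}\,\mathbf e_1\qquad(1\le j\le N).$$
Then $|\xi_i\cdot(v_j-v_i)|\ge\pi\lambda L|i-j|$, so (10) holds. Also $ck/\Lambda\le N\le k$.

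**Family B** ($r\in\{3,4\}$ and $d\ge r+1$). Put $k=M^2$ and $N=M^r$. For $j\in\{1,\dots,M\}^r$, put
$$\xi_j=2\pi\,(2Mj,\,M^2,\,0),\qquad v_j=\frac1{16}\Big(\frac jM,\,1-\frac{|j|^2}{M^2},\,0\Big).$$
The velocities lie on a paraboloid and the frequencies are normal to it. Direct calculation gives
$$\xi_j\cdot v_j=\frac\pi8(M^2+|j|^2),\qquad\xi_i\cdot(v_j-v_i)=-\frac\pi8|i-j|^2.$$
Since $\sum_{i\ne j}|i-j|^{-4}\le C\log M$ for $r\le4$, (10) holds.

Put $\Theta_j(t,x)=\xi_j\cdot(x-tv_j)$. For signs $\varepsilon_j=\pm1$, define
$$\chi=-\sum_i\varepsilon_i\frac{\cos\Theta_i}{|\xi_i|^2},\qquad H=D^2\chi=\sum_i\varepsilon_i\,\hat\xi_i\otimes\hat\xi_i\cos\Theta_i,\qquad\psi=\Delta\chi,$$
$$K_j=\sum_{i\ne j}\varepsilon_i\frac{(\hat\xi_i\cdot v_j)^2}{\xi_i\cdot(v_j-v_i)}\sin\Theta_i.$$
These functions satisfy
$$Hv_j\cdot v_j=\varepsilon_j(\hat\xi_j\cdot v_j)^2\cos\Theta_j+(\partial_t+v_j\cdot\nabla)K_j. \tag{11}$$

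We choose the signs so that, on $[0,1]\times\mathbb T^d$,
$$\|H\|_\infty+\|\psi\|_\infty\le C\sqrt{N\Lambda},\qquad\max_j\|\nabla K_j\|_\infty\le Ck\Lambda. \tag{12}$$
This is possible by the argument of Salem and Zygmund [SZ]. A sum $\sum\varepsilon_ic_i\cos\Theta_i$ has Lipschitz constant at most $Ck^2\|c\|_{\ell^2}$. Take independent random signs and apply Hoeffding's inequality on a net of mesh $k^{-2}$. The supremum of the sum is then at most $C\sqrt\Lambda\,\|c\|_{\ell^2}$, except with probability at most $k^{-3}$. There are only $O(k^2)$ such sums in (12), and (10) bounds their coefficient norms.

### 5.2 The data

We treat two cases together.

- **Periodic case.** The domain is $\mathbb T^d$, either family is used, and $b\equiv1$.
- **Interval case.** The domain is a fixed compact interval $I$. We use Family A with $d=1$ and $\lambda\le|I|/2$. We fix a nonzero smooth function $0\le b\le1$ supported in the interior of the left half of $I$.

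Set
$$\theta=k^{-2}\Lambda^{-4},\qquad\rho_j=\theta\,b(x-tv_j)(1+\varepsilon_j\cos\Theta_j),\qquad\rho_0=1-\sum_{j=1}^N\rho_j.$$
For large $k$ we have $\rho_0\ge1/2$. Define the background momentum by
$$m=-\theta\sum_j\varepsilon_j(\hat\xi_j\cdot v_j)\hat\xi_j\cos\Theta_j\quad\text{(periodic case)},\qquad m=-\sum_jv_j\rho_j\quad\text{(interval case)}.$$
In both cases $\partial_t\rho_0+\operatorname{div}m=0$. In the interval case $m$ vanishes near $\partial I$.

For $j\ge1$, let $\tilde\eta_j$ transport $\rho_j(0)$ along straight lines with velocity $v_j$. Let $\tilde\eta_0$ transport $\rho_0(0)$ along the smooth field $m/\rho_0$. Then $\tilde\eta=\sum_{j=0}^N\tilde\eta_j$ is incompressible. Our datum is its endpoint law $\gamma=\sum_{j=0}^N\gamma_j$. The flow $\tilde\eta$ serves only as a competitor.

**Proposition 6.** Fix a nonzero $\zeta\ge0$ in $C_c^\infty(0,1)$. For all large $k$, every minimizer $\eta$ with datum $\gamma$ satisfies
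$$Y:=E_\eta\int_0^1\zeta(t)\,H(t,\omega)\dot\omega\cdot\dot\omega\,dt\ge cN\theta .$$

*Proof.* Decompose $\eta=\sum_{j=0}^N\eta_j$, where $\eta_j=\frac{d\gamma_j}{d\gamma}(\omega(0),\omega(1))\,\eta$. Then $\eta_j$ has endpoint law $\gamma_j$. For a path of $\eta_j$ with $j\ge1$, put
$$\ell(t)=\omega(0)+tv_j,\qquad a=\|\dot\omega-v_j\|_{L^2(0,1)}.$$
Note that $\operatorname{dist}(\omega(t),\ell(t))\le a$.

**Step 1: a potential for the background.** We claim there are a smooth $\varphi$ and a number $\delta$ with $\delta^2\le C\theta$ such that, with $P=-\partial_t\varphi-\frac12|\nabla\varphi|^2$,
$$\|\nabla\varphi\|_\infty+\|\nabla P\|_\infty\le\delta,\qquad\iint\rho_0\Big|\frac m{\rho_0}-\nabla\varphi\Big|^2\le CN\theta^2. \tag{13}$$

In the periodic case take $\varphi=0$ and $\delta=0$, and use orthogonality.

In the interval case, let $\bar m$ and $\bar\rho_0$ be $m$ and $\rho_0$ with the cosine terms deleted. Take $\partial_x\varphi=\bar m/\bar\rho_0$. This function and its first derivatives are $O(N\theta)$. So we may take $\delta=CN\theta$, and $\delta^2\le C\theta$ because $N\le k$.

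For $B$ compactly supported in $I$ and bounded in $C^2$, two integrations by parts give
$$\Big|\int B\cos\Theta_i\Big|+\Big|\int B\cos(\Theta_i+\Theta_j)\Big|\le\frac C{k^2},\qquad\Big|\int B\cos(\Theta_i-\Theta_j)\Big|\le\frac C{L^2|i-j|^2}\quad(i\ne j). \tag{14}$$
Expanding the squares gives $\|m-\bar m\|_2^2+\|\rho_0-\bar\rho_0\|_2^2\le CN\theta^2$. This proves (13).

**Step 2: the beams remain almost straight.** Let $\mathcal L(\omega)=\int_0^1(\frac12|\dot\omega|^2-P(t,\omega))\,dt$. Both $\eta$ and $\tilde\eta$ are incompressible, so minimality gives $E_\eta\mathcal L\le E_{\tilde\eta}\mathcal L$.

For background paths we use the identity
$$\mathcal L(\omega)=\tfrac12\int|\dot\omega-\nabla\varphi|^2+\varphi(1,\omega(1))-\varphi(0,\omega(0)).$$
The endpoint terms have the same integral under $\eta_0$ and $\tilde\eta_0$.

For a beam path, $n=\int(\dot\omega-v_j)$ belongs to $\mathbb Z^d$, and it is zero in the interval case. Thus $|n|\le|n|^2\le a^2$, and
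$$\mathcal L(\omega)-\mathcal L(\ell)\ge\tfrac12a^2+v_j\cdot n-\delta a\ge\tfrac14a^2-\delta a\ge\tfrac18a^2-2\delta^2.$$
The beams have total mass at most $CN\theta$. Summing and using (13), we get
$$E_{\eta_0}\int|\dot\omega-\nabla\varphi|^2+\sum_{j\ge1}E_{\eta_j}a^2\le CN\theta^2.$$
By Cauchy–Schwarz, it follows that
$$E_{\eta_0}\int|\dot\omega|^2\le C(N\theta^2+\delta^2),\qquad\sum_{j\ge1}E_{\eta_j}(a+a^2)\le CN\theta^{3/2}. \tag{15}$$

**Step 3: reduction to straight lines.** By (12) and (15), the background contributes at most $C\sqrt{N\Lambda}\,(N\theta^2+\delta^2)$ to $|Y|$. This is $o(N\theta)$. Here we use $N\le k^2$ in the periodic case, and $N\le k$ and $\delta=CN\theta$ in the interval case.

In the beams, replacing $H\dot\omega\cdot\dot\omega$ by $Hv_j\cdot v_j$ costs at most $C\sqrt{N\Lambda}\,N\theta^{3/2}=o(N\theta)$.

Next we replace $\omega$ by $\ell$ in the argument of $H$, using (11). The first term in (11) is $Ck$-Lipschitz. For the second, the chain rule gives
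$$\int\zeta\,(\partial_t+v_j\cdot\nabla)K_j(t,\omega)=-\int\dot\zeta\,K_j(t,\omega)-\int\zeta\,\nabla K_j(t,\omega)\cdot(\dot\omega-v_j).$$
Subtract the same identity for $\ell$. The difference is at most $C\|\nabla K_j\|_\infty a\le Ck\Lambda a$. By (15), the total replacement error is at most
$$Ck\Lambda N\theta^{3/2}=CN\theta/\Lambda .$$
We have shown that
$$Y=\sum_{i,j\ge1}\varepsilon_i(\hat\xi_i\cdot v_j)^2\iint\zeta\,\rho_j\cos\Theta_i\,dx\,dt+o(N\theta).$$

**Step 4: the main term.** In the periodic case the double sum equals, by orthogonality,
$$\frac\theta2\Big(\int\zeta\Big)\Big(\int b\Big)\sum_j(\hat\xi_j\cdot v_j)^2 .$$
In the interval case, (14) gives the same expression up to an error $C\theta(N^2k^{-2}+NL^{-2})=o(N\theta)$. By (10), the expression is at least $cN\theta$. ∎

### 5.3 Proof of Theorem 3

For $f$ on $\mathbb T^d$ or $\mathbb R$ and $1<s\le2$, let
$$[f]_s=\sup_{y\ne0}|y|^{-s}\|f(\cdot+y)+f(\cdot-y)-2f\|_{L^1}.$$
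For $s<2$, we have the standard bound $[f]_s\le C\|f\|_{W^{s,1}}$. On $\mathbb R$, $[f]_2$ is at most the total variation of $f''$.

Take an even Schwartz function $\Phi$ of integral one whose Fourier transform is supported in the open unit ball. Put $\Phi_k=k^d\Phi(k\,\cdot)$. Then $\Phi_k*\psi=0$ and $\|f-\Phi_k*f\|_1\le Ck^{-s}[f]_s$. By (12),
$$\Big|\int f\,\psi(t)\,dx\Big|\le Ck^{-s}\sqrt{N\Lambda}\,[f]_s. \tag{16}$$

In the periodic case, (2) gives $\iint\zeta p\psi=-Y$. Proposition 6 and (16) imply
$$\int\zeta\,[p(t)]_s\,dt\ge c\,k^{s-2}\sqrt N\,\Lambda^{-9/2}. \tag{17}$$
For Family A, this diverges when $s>3/2$. For Family B, $\sqrt N=k^{r/4}$, so it diverges when $s>2-r/4$.

Choose $\zeta$ supported in $T$. Use Family A for $d\le3$, Family B with $r=3$ for $d=4$, and Family B with $r=4$ for $d\ge5$. This proves the theorem for $s<2$, and larger $s$ follow by embedding. ∎

In the interval case, $Y=\iint\zeta e\psi$. Extending $e$ by zero to $\mathbb R$, the same argument gives
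$$\int\zeta\,[e(t)]_s\,dt\ge c\,k^{s-3/2}\Lambda^{-5}\longrightarrow\infty\qquad(3/2<s\le2). \tag{18}$$

## 6. A single counterexample

We place infinitely many interval examples side by side. We must show that they do not interact.

### 6.1 Gluing intervals

**Lemma 7 (rearrangement).** Let $I$ be a compact interval. Let $\nu$ be a finite-action measure on paths in $\mathbb R$ whose marginals at times $0$ and $1$ are Lebesgue measure on $I$. Suppose its marginal at time $t$ has density at most $R(t)$, where $R$ is bounded. Then there is an incompressible flow in $I$ with the same endpoint law and with action at most
$$\tfrac12\int_0^1R(t)^2\,E_\nu|\dot\omega(t)|^2\,dt .$$

*Proof.* Replace each path $\omega$ by its rank,
$$y(t)=\min I+\nu\{\sigma:\sigma(t)\le\omega(t)\}.$$
The marginals have no atoms, so $y(t)$ has Lebesgue law on $I$. Also $y=\omega$ at times $0$ and $1$.

To estimate the action, let $Z$ be an independent standard Gaussian variable, with distribution function $G$. Put $X=\omega+\epsilon Z$ and
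$$y_\epsilon(t)=\min I+\int G\Big(\frac{X(t)-\sigma(t)}\epsilon\Big)d\nu(\sigma).$$
Then $|y_\epsilon-y|\le\epsilon\|R\|_\infty(|Z|+1)$. Let $\rho^\epsilon(t,\cdot)\le R(t)$ be the density of $X(t)$. Differentiation under the integral gives
$$\dot y_\epsilon=\rho^\epsilon(t,X)\big(\dot\omega-E[\dot\omega\mid X(t)]\big).$$
Hence $E|\dot y_\epsilon|^2\le R(t)^2E_\nu|\dot\omega|^2$. Let $\epsilon\to0$, and use lower semicontinuity of the action and Fatou's lemma. ∎

Let $J$ be the closed interval with centre $1/2$ and length $\kappa$, where $\kappa\le1/2$ is a small absolute constant.

**Lemma 8 (gluing).** Let $I_n\subset J$ be finitely or countably many disjoint compact intervals. Let $\eta_n$ be a minimizer on $I_n$, with energy density $e_n$ extended by zero. Let $\eta$ be the sum of the $\eta_n$ and of the flow at rest outside $\bigcup I_n$. Keep the coordinates $x_2,\dots,x_d$ at rest and uniformly distributed. The resulting flow is minimizing in both $[0,1]^d$ and $\mathbb T^d$. Up to a function of time, its pressure is
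$$p(t,x)=-\sum_ne_n(t,x_1).$$

*Proof.* Projecting a competitor onto its first coordinate does not increase its action. So it suffices to prove minimality for $d=1$.

*The interval.* Given a competitor, apply Lemma 7 with $R=1$ to its paths starting in $I_n$. Their action is at least $\mathcal A(\eta_n)$. Summing over $n$ proves minimality.

*The circle.* Let $\nu$ be a minimizer on $\mathbb T$. By (F1), $\mathcal A(\nu)\le\mathcal A(\eta)\le C\kappa^3$, and so $E_\nu|\dot\omega(t)|^2\le C\kappa^3$ for almost every $t$.

Keep only the paths starting in $J$, and lift them to $\mathbb R$. Their density is at most $1$. Let $\mu$ be the mass of those whose lift ends outside $J$. Each of these has displacement at least $1/2$, hence action at least $1/8$.

If such a path has endpoints $x,y\in J$ modulo $1$, replace it by
$$(1-t)x+ty+r(t)Z,\qquad r(t)=\kappa\min(t,1-t)^{2/3},$$
where $Z$ is independent and uniform on $[-1,1]$. The new paths have total action at most $C\kappa^2\mu$.

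Their density is at most $\mu/(2r)$. It is also at most $2$. Indeed, for $t\le1/2$, only paths with $x$ within $2r$ of a given point can reach that point, and these have mass at most $4r$. For $t\ge1/2$, argue with $y$ instead.

Apply Lemma 7 on $J$ with $R=1+\min(2,\mu/(2r))$. Since $R^2\le\min(9,1+2\mu/r)$, the resulting action is at most
$$\mathcal A(\nu)-\frac\mu8+C\kappa^3\mu\int_0^1\frac{dt}{r}+C\kappa^2\mu\le\mathcal A(\nu)-\frac\mu8+C\kappa^2\mu .$$
For small $\kappa$ this is at most $\mathcal A(\nu)$. Adding particles at rest outside $J$ gives a competitor on $[0,1]$. Hence $\mathcal A(\eta)\le\mathcal A(\nu)$.

*The pressure.* The first coordinate stays in $[0,1]$, where every smooth function is a derivative. By the observation preceding (2), the term containing $\partial_t\alpha$ in (1) vanishes. With $e=\sum e_n$, which depends only on $(t,x_1)$, we get
$$\langle p,\operatorname{div}\alpha\rangle=-\iint e\,\partial_1\alpha_1=-\iint e\operatorname{div}\alpha .\qquad∎$$

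### 6.2 Proof of Theorem 1

Choose disjoint open intervals $V_n\subset J$ that converge to the point $1/2$. Choose compact intervals $I_n\subset V_n$ of positive length, and cutoffs $\beta_n\in C_c^\infty(V_n)$ equal to $1$ on $I_n$.

**Part (a).** Take exponents $\sigma_i\in(3/2,2)$ decreasing to $3/2$. Take nonzero test functions $\zeta_l\ge0$ such that every nonempty open time interval contains the support of one of them. There are constants $C_{n,i}\ge1$ such that
$$[\beta_nf]_{\sigma_i}\le C_{n,i}\|f\|_{W^{\sigma_i,1}(V_n)}.$$
By (18), we can choose a datum on $I_n$ whose minimizers satisfy
$$\int\zeta_l\,[e_n(t)]_{\sigma_i}\,dt>n\,C_{n,i}\qquad(i,l\le n). \tag{19}$$

We may assume that this datum is induced by a permutation of equal subintervals of $I_n$. Indeed, such permutations are weakly dense among all data ([BG]; see also [AF09, §2]). By Lemma 8 with a single interval, $-e_n$ is a pressure on the circle. So (F4) shows that the pairings
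$$\iint e_n\,\zeta_l\psi=\iint e_n\,\partial_x(\zeta_l\partial_x\chi)$$
depend continuously on the datum. The bounds (19) follow, through (16), from lower bounds on finitely many of these pairings. They therefore survive a sufficiently close approximation.

Let $h$ be the chosen permutation on each $I_n$, and the identity elsewhere. By Lemma 8, the pressure is $p=-\sum e_n$, and $\beta_np=-e_n$. By (19),
$$\int\zeta_l\,\|p(t)\|_{W^{\sigma_i,1}(V_n)}\,dt>n\qquad(n\ge i,l).$$
Every neighbourhood of $1/2$ contains all but finitely many $V_n$. Since $p$ depends only on $(t,x_1)$, this proves (a) in every dimension.

**Part (b).** Fix $n$. For a minimizer on the unit interval, let $F(t)\in[0,\infty]$ be the total variation of $\partial_x^2e(t)$ on $\mathbb R$. By (18) with $s=2$, we can choose this minimizer so that
$$\min\Big(\int_{1/4}^{1/2}F,\ \int_{1/2}^{3/4}F\Big)>\frac{4n}{|I_n|}.$$

Choose $M$ disjoint compact subintervals of $I_n$, each of length $|I_n|/(2M)$. Let $a_1,\dots,a_M\in(0,1/2)$. In the $i$-th subinterval, place the restriction of the minimizer to the times $[a_i,a_i+1/2]$, rescaled in space and to the time interval $[0,1]$. Each copy is minimizing by (F1).

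The second derivative of the total energy density of these copies has total variation
$$F_n(t)=\frac{|I_n|}{8M}\sum_{i=1}^MF(a_i+t/2).$$
Take the $a_i$ independent and uniform. For each $t$, the law of large numbers for nonnegative variables gives, almost surely,
$$F_n(t)\longrightarrow\frac{|I_n|}4\int_{t/2}^{(t+1)/2}F>n\qquad(M\to\infty).$$
The last inequality holds because the interval of integration contains $[1/4,1/2]$ or $[1/2,3/4]$. By Fubini's theorem, we can fix $M$ and the $a_i$ so that $F_n>n$ outside a set of times of measure $2^{-n}$.

Glue all the copies, for all $n$, by Lemma 8. By the Borel–Cantelli lemma, for almost every $t$ the total variation of $\partial_1^2p(t)$ on $V_n$ exceeds $n$ for all large $n$. So $D_x^2p(t)$ is not a finite measure near any point of $\{x_1=1/2\}$. The Hessian of a semiconcave function is a locally finite measure, so $p(t,\cdot)$ is not semiconcave there. ∎

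## References

[AF08] L. Ambrosio, A. Figalli, *On the regularity of the pressure field of Brenier's weak solutions to incompressible Euler equations*, Calc. Var. PDE 31 (2008).

[AF09] L. Ambrosio, A. Figalli, *Geodesics in the space of measure-preserving maps and plans*, Arch. Ration. Mech. Anal. 194 (2009).

[AF10] L. Ambrosio, A. Figalli, *Lecture notes on variational models for incompressible Euler equations*, arXiv:1009.3419.

[Ba] A. Baradat, *Continuous dependence of the pressure field with respect to endpoints for ideal incompressible fluids*, arXiv:1802.05963.

[B89] Y. Brenier, *The least action principle and the related concept of generalized flows for incompressible perfect fluids*, J. Amer. Math. Soc. 2 (1989).

[B93] Y. Brenier, *The dual least action problem for an ideal, incompressible fluid*, Arch. Ration. Mech. Anal. 122 (1993).

[B99] Y. Brenier, *Minimal geodesics on groups of volume-preserving maps and generalized solutions of the Euler equations*, Comm. Pure Appl. Math. 52 (1999).

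[B13] Y. Brenier, *Remarks on the minimizing geodesic problem in inviscid incompressible fluid mechanics*, Calc. Var. PDE 47 (2013); arXiv:1011.1104.

[BG] Y. Brenier, W. Gangbo, *$L^p$ approximation of maps by diffeomorphisms*, Calc. Var. PDE 16 (2003).

[C] P. Cardaliaguet, *A note on the regularity of solutions of Hamilton–Jacobi equations with superlinear growth in the gradient variable*, ESAIM COCV 15 (2009).

[CL] L.-P. Chaintron, D. Lacker, *Geodesic convexity and strengthened functional inequalities in submanifolds of Wasserstein space*, arXiv:2508.13698.

[CP] L.-P. Chaintron, M. Picco, *A Dacorogna–Moser construction of transport maps on $\mathbb R^d$ with application to geodesics on the space of couplings*, arXiv:2607.23241.

[D] S. Daudin, *Optimal control of the Fokker–Planck equation under state constraints in the Wasserstein space*, arXiv preprint (2021); J. Math. Pures Appl. (2023).

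[FM] A. Figalli, V. Mandorino, *Fine properties of minimizers of mechanical Lagrangians with Sobolev potentials*, Discrete Contin. Dyn. Syst. 31 (2011).

[FS] C. Fefferman, E. M. Stein, *$H^p$ spaces of several variables*, Acta Math. 129 (1972).

[LS] H. Lavenant, F. Santambrogio, *New estimates on the regularity of the pressure in density-constrained mean field games*, arXiv:1811.09147.

[SZ] R. Salem, A. Zygmund, *Some properties of trigonometric series whose terms have random signs*, Acta Math. 91 (1954).
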